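# The scaling limit of random planar maps with high degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budd and Curien conjectured that Boltzmann planar maps with high-degree vertices converge, in the dilute phase, to random metric spaces that they called stable spheres. They predicted that these spaces are homeomorphic to the sphere and have Hausdorff dimension $(a-\frac12)/(a-2)$. We prove the convergence, the topology and the dimension for every $a\in(2,5/2)$.

## 1. Results

Fix an admissible, critical, non-generic weight sequence $q_k\sim c\,\kappa_{\mathbf q}^{k-1}k^{-a}$ as in [BC], with $2<a<5/2$. Put
$$\beta=a-2,\qquad \alpha=a-1,\qquad \theta=a-\tfrac12,\qquad \mathsf d=\theta/\beta .$$
We work directly with the dual maps. Let $\mu$ be the finite measure on rooted planar maps with even vertex degrees that gives weight $q_k$ to each vertex of degree $2k$. Let $B_n^\dagger$ have law $\mu$ conditioned on $n$ faces. For even $\ell$, let $\mathbb P_\ell$ be $\mu$ conditioned on the root vertex $o$ having degree $\ell$. A map $G$ carries its graph distance $d$, and $|G|$ is its number of faces.

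**Theorem 1.** *The spaces $n^{-1/\mathsf d}B_n^\dagger$ converge in distribution for the Gromov–Hausdorff topology. The limit is almost surely homeomorphic to $\mathbb S^2$ and has Hausdorff dimension $\mathsf d$.*

**Theorem 2.** *Under $\mathbb P_\ell$, the pair $(\ell^{-\beta}G,\ \ell^{-\theta}|G|)$ converges in distribution as $\ell\to\infty$. The limit space is almost surely homeomorphic to $\mathbb S^2$ and has Hausdorff dimension $\mathsf d$.*

**Previous results.** Theorem 1 was conjectured in [BC]; see also [B2]. The known limit theorems describe the map as seen from its root:

* [BC] treats the growth of balls.
* [BBCK] treats the lengths of the cycles at each height, and [BCR] develops the theory of the associated trees.
* Kammerer [K] obtains the limit of the tree of first-passage geodesics to the root, and leaves convergence of the metric as a conjecture.

To my knowledge, neither convergence of the metric nor the topology of subsequential limits was known for any $a\in(2,5/2)$. The primal maps, which have large faces, converge to a different space, the stable carpet [CMR]. A candidate limit for the boundary case $a=2$ is studied in [CLE].

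**Method.** As in the work of Le Gall [LG] and Miermont [M2] on the Brownian map, we approximate geodesics by boundedly many pieces of geodesics to the root. Their proofs use labelled trees, whereas ours uses peeling. Section 5 shows that replacing a short path by such pieces costs only an arbitrarily small power of its length. Section 6 shows that pairs of nearby high-degree vertices make the replacement free outside a polynomially small part of a geodesic. Section 7 proves that the geodesics to the root converge, adapting to layers the backward viewpoint of [K].

**Conventions.** We omit integer parts. Constants $c,C$ may depend on $\mathbf q$ and on fixed exponents. "W.h.p. as $r\to0$" means that the probability tends to $1$ when first $\ell\to\infty$ and then $r\to0$. The default law is $\mathbb P_\ell$.

## 2. Peeling

A partially explored map has dangling half-edges. Those lying in one of its faces form a cyclic sequence $K$, called a *hole*, of length $|K|$. The *filling* of $K$ is obtained by collapsing everything outside $K$ to a root vertex. An *inner path* is a path of the filling that starts with a half-edge of $K$ and does not visit that root vertex except at its ends. To *peel* a half-edge is to reveal its other half.

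We use the following facts from [B1, BC]. There is a centred law $\nu$ on $\mathbb Z$ with $\nu(\pm k)\sim c_\pm k^{-a}$ and $c_\pm>0$. Put $w(p)=\nu(-p-1)>0$ and $b(p)=4^{-p}\binom{2p}p$. The function $pb(p)\mathbf 1_{p>0}$ is $\nu$-harmonic on the positive integers. During any peeling exploration the fillings are independent, with laws $\mathbb P_{|K|}$. A step in a hole of length $2p$ does one of the following:

* it finds a new vertex of degree $2k+2$, with probability $\nu(k)w(p+k)/w(p)$;
* it matches the peeled half-edge with another one, leaving holes of lengths $2i$ and $2j$ where $i+j=p-1$, with probability $w(i)w(j)/(2w(p))$.

In particular,
$$P(\text{a step leaves two holes of length}\ge x)\le C(1+x)^{-\alpha}.\tag{1}$$

The total weight of maps with two rooted vertices of degrees $2p,2p'$, not counting the weights of these two vertices, is $\kappa_{\mathbf q}^{-p-p'}\frac{pp'}{p+p'}b(p)b(p')$ [CF, Theorem 1]. Summing over $p'$ gives
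$$\mathbb E_\ell\,\#\{x\ne o:\deg x\ge s\}\le C(\ell/s)^\theta .\tag{2}$$
The case $p'=1$ shows that the mean number $v(L)$ of edges under $\mathbb P_L$ satisfies
$$v(2p)=\text{const}\cdot b_1(p)/w(p)\asymp p^\theta,\qquad b_1(p)=\tfrac p{p+1}b(p).$$

The sum over holes $\sum_K v(|K|)$ is a supermartingale. By harmonicity, $\sum_K(|K|+2)v(|K|)$ is a martingale; compare [BBCK]. Hence
$$\mathbb P_L(\text{some hole reaches length }x)\le C(L/x)^{\theta+1}.\tag{3}$$
Applying this to the first holes shorter than $\varepsilon\ell$ gives
$$\mathbb P_\ell(\text{a hole shorter than }\varepsilon\ell\text{ later produces one of length}\ge\zeta\ell)\le C\varepsilon\zeta^{-\theta-1}.\tag{4}$$

**Following one hole.** We use two rules. The *main rule*, under $\mathbb P_L$, keeps the longer hole, with ties decided by a coin. The *pointed rule* is used under the law $\mathbb P_L^\bullet$ of the map with a distinguished *target* edge. It keeps the hole containing the target, and dies when the target is revealed.

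We compare both with the *free law*, whose steps are i.i.d. A free step finds a vertex of degree $2k+2$ with probability $\nu(k)$. It matches across $2i$ half-edges on a given side, and discards them, with probability $w(i)/2$.

Let $L_{(n)}$ be the length after $n$ steps. The main rule has density $w(L_{(n)}/2)/w(L/2)$ on trajectories that keep the longer hole, with a factor $\frac12$ for each tie. The pointed rule has density $b_1(L_{(n)}/2)/b_1(L/2)$. So under the pointed rule $(L_{(n)}+2)\mathbf 1_{\rm alive}$ is a martingale, and for even $j\in[2,L/2]$,
$$P(L\to j)\asymp L^{-\theta}j^{-1/2},\qquad P(L\to\text{death})\asymp L^{-\theta}.\tag{5}$$
Under both rules, a step finds a vertex of degree $k$ with probability $O(k^{-a})$.

A centred walk whose steps have tails $O(x^{-\alpha})$ satisfies $P(\max_{n\le N}|S_n|>x)\le CNx^{-\alpha}$, by truncation and Kolmogorov's inequality. Both densities are bounded while the length is at least $L/4$. With (5), this gives for both rules
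$$P\Big(\max_{n\le N}|L_{(n)}-L|>x\Big)\le CNx^{-\alpha}\qquad(x\le L/2).\tag{6}$$

**Faces are small.** Peel repeatedly next to the root corner. Each step closes its face with probability at least $c$, so the degree of that face has an exponential tail. By re-rooting and $v(2)<\infty$,
$$\mu(\text{some face has degree}\ge D)\le \inf_N\,(C/N+CNe^{-cD})\le Ce^{-c'D}.$$
Our conditionings have polynomial mass (for $B_n^\dagger$, see (10)). So with probability tending to one, all faces have degree at most $\log^2\ell$ under $\mathbb P_\ell$, and at most $\log^2n$ in $B_n^\dagger$.

## 3. Layers and the spine

A *layer* is performed in a hole $C$ as follows. Call its half-edges old, choose one uniformly, and peel the old half-edges in cyclic order from there, skipping those already matched. The resulting holes are the *children* of $C$. The *parent* of a new vertex, and of its new half-edges, is the old half-edge that found it. The parent map from a child to $C$ preserves cyclic order.

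Start from the half-edges of $o$ and iterate. The holes obtained after $t$ layers are the *cycles of level $t$*. Their half-edges belong to vertices of height $h=d(o,\cdot)$ equal to $t$. The parent edges form a spanning tree, whose ancestral *lines* are geodesics to $o$. The other edges are *non-tree edges*. Distances between half-edges of one cycle are measured along the cycle unless stated otherwise.

The *shape* of a layer is the layer seen from its starting half-edge. By the Markov property, **given all the shapes, the layers are glued together with independent uniform rotations.**

Follow one hole through a layer. Let $F_n$ be the number of half-edges removed at or ahead of the peeled position in $n$ steps. Let $B_n$ be the net number added behind it. Under the free law, $(F,B)$ is a random walk whose steps have tails $O(x^{-\alpha})$. The walk $F$ is strictly increasing. Both coordinates have the same mean $m\ge1$, because $\nu$ is centred.

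For an interval of steps, let $\Theta$ be the oscillation of $(F_n-mn,B_n-mn)$. A half-edge created at step $n$ has position between $B_{n-1}$ and $B_n$, and its parent has position $F_{n-1}+1$. This gives:

**(F)** Over an interval of steps within a layer, the map sending newly created half-edges to their parents, and the others to themselves, changes arc lengths by $O(1+\Theta)$. A complete layer from length $L$ takes $(L+O(1+\Theta))/m$ steps.

**Lemma 3.1.** *Follow either rule from length $L$. Let $L_j$ be the length after $j$ layers. Let $k_j$ be the number of descendants in that cycle of a given arc of length $k$. For $u\le\frac12$, with probability at least $1-Cu^{-2}Rk^{-\beta}$, both $k_j/k$ and $L_j/L$ stay in $[1-u,1+u]$ for $j\le R$.*

*Proof.* The claim for $L_j$ follows from (6), since a layer from length $L_j$ takes at most $L_j$ steps.

Consider one free layer. We may assume that the arc does not contain the starting point, by splitting it in two. It is peeled within the $k$ steps that follow the time at which $F$ reaches it. Let $\Theta$ refer to these steps. Then
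$$|k_1-k|\le C(1+\Theta+Y),$$
where $Y$ is the sum of:

* the overshoots of $F$ at the two ends of the arc and at the end of the layer;
* the largest falls of $B$ below its initial value and below its value when the arc is finished.

Each overshoot has tail at most $\sum_j C(x+j)^{-\alpha}\le Cx^{-\beta}$. The falls have the same tail, by the maximal inequality applied at the times $2^jx$. Under either rule, the length halves during the layer with probability $O(L^{-\beta})$, and otherwise the density is bounded. Thus
$$P(|k_1-k|>x)\le Ckx^{-\alpha}\qquad(x\le k).$$
Also, $k_1$ is dominated by a sum of $k$ i.i.d. variables with tails $O(x^{-\alpha})$. Together these bounds give $E[k_1;k_1>3k/2]\le Ck^{1-\beta}$.

By the uniform rotations, $k_j/L_j$ is a martingale given the shapes; we freeze it at death. Its first relative increment $X$ satisfies $E\min(X^2,|X|)\le Ck^{-\beta}$. This follows from the preceding bounds, using $E[1+X\mid L_1]=1$ on the event $L_1<L/2$. Stop when $k_j/k$ or $L_j/L$ leaves $[\frac12,\frac32]$. Apply Doob's inequality to the truncated increments and Markov's inequality to the remainder. ∎

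Under $\mathbb P^\bullet$, the cycles $C_0,C_1,\dots$ containing the target form the *spine*. The half-edge whose peeling reveals the target, together with its ancestors, gives one *mark* on each $C_j$. Let $\gamma_j$ be the vertex of that mark. Let $\mathcal F_j$ record everything outside the filling of $C_j$, and the marks up to level $j$. The uniform rotations imply two facts.

**(S1)** Given the shapes, the positions of the marks, each read in the layer below it, are independent and uniform.

**(S2)** Under $\mathbb P_L^\bullet$, the first mark is uniform and independent of the map seen from it. Given $\mathcal F_j$, the filling of $C_j$ seen from its mark has this same law with $L=|C_j|$.

A half-edge of a cycle is an *$s$-hub* if its vertex has at least $s$ half-edges on that cycle. It is *$s$-deep* if the $s$ half-edges on each side of it belong to its vertex.

**Lemma 3.2.** *Under $\mathbb P_L^\bullet$:*

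(a) *If $s\ge s_0$ and $L\ge100s$, the mark of $C_1$ is $s$-deep with probability at least $cs^{-\beta}$.*

(b) *If $s\le S$, the mark of $C_1$ is within $4S$ of a half-edge of a vertex of degree at least $s$ with probability at most $CSs^{-\alpha}$.*

(c) *The expected number of spine cycles is at most $CL^\beta$.*

*Proof.* (a) Fix $n\le L/(4m)$. With probability at least $cs^{-\alpha}$, free step $n$ finds a vertex of degree in $[8s,16s]$. Given this, the following hold together with probability at least $\frac12$: the other steps have oscillation at most a small multiple of $L$; the walk $B$ never later falls $s$ below $B_n$; and the final overshoot is at most $s$.

On this event the vertex has at least $3s$ deep half-edges, $L_1\le2L$, and the density is bounded below. Sum over $n$ and use (S1).

(b) If $L\le S$, use a union bound over the steps. Otherwise discard the event $L_1<L/2$, which has probability $O(L^{-\beta})$. A vertex of degree $k$ accounts for at most $k+8S$ positions of the mark, and $\sum_{k\ge s}k^{-a}(k+8S)\le CSs^{-\alpha}$.

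(c) For $s=L/100$ the events in (a) are disjoint, so $P(L_1\ge1.05L)\ge cL^{-\beta}$ for large $L$. The process $X_j=(L_j+2)\mathbf 1_{\rm alive}$ is a martingale. Strict concavity gives $EX_1^\beta\le X_0^\beta-c$. This also holds for bounded $L$, because the spine dies almost surely and so $X_1$ is not constant. Sum over the levels. ∎

**Lemma 3.3 (transfer).** *Let $\mathcal B$ be a property of a half-edge of a cycle that is determined outside the filling of that cycle. Then*
$$\mathbb P_L(\text{some cycle has at least }s\text{ half-edges with }\mathcal B)\le C(L/s)^\theta\,\mathbb P_L^\bullet(\text{some mark has }\mathcal B).$$

*Proof.* Consider those cycles $C$ of this kind that have no ancestor of this kind. The spine contains at most one of them. So the pointed probability is at least $\mathbb E_L\sum_C\frac{s}{|C|}\frac{v(|C|)}{v(L)}$. Each term is at least $c(s/L)^\theta$. ∎

## 4. Macroscopic structure

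**Lemma 4.1.** *Fix $0<\kappa<\beta$ and $A>0$. For $L\le\ell$ and $\zeta\le1$,*
$$\mathbb P_L(\text{some line has }C\zeta^{\beta-\kappa}\ell^\beta\text{ consecutive levels without a }\zeta\ell\text{-hub})\le C(L/\ell)^\theta\zeta^A .$$

*Proof.* From any state, with probability at least $c$, within $Cs^\beta$ levels the spine dies or has a mark that is a $2s$-hub. To see this, use Lemma 3.2(a) while the length exceeds $Cs$, and Lemma 3.2(c) once it does not.

Put $T_s=s^\beta(\ell/s)^\kappa$. Iterating, and using Lemma 3.2(c) again, the probability of $T_s$ consecutive marks without a $2s$-hub is at most $C(\ell/s)^\beta e^{-c(\ell/s)^\kappa}$.

Apply Lemma 3.3 to the $s$-hubs of level at least $T_s$ that have no $2s$-hub among their $T_s$ nearest ancestors. Sum over $s=1,2,4,\dots\le\zeta\ell$. Every half-edge is a $1$-hub. So outside the resulting event, each line reaches a $\zeta\ell$-hub or the root within $\sum_s T_s\le C\zeta^{\beta-\kappa}\ell^\beta$ levels. ∎

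Taking $\zeta=1$ and using (3) gives
$$\mathbb P_L(\max h>x^\beta)\le C(L/x)^\theta.\tag{7}$$
Lemma 4.1 and (2) show that $\ell^{-\beta}G$ is tight. They also cover it by $\zeta^{-\theta-\kappa}$ balls of radius $C\zeta^{\beta-\kappa}$, except with probability $O(\zeta^\kappa)$. By Borel–Cantelli, **every subsequential limit has dimension at most $\mathsf d$.**

The *$\varepsilon$-skeleton* consists of the cycles which, together with all their ancestors, have length at least $\varepsilon\ell$. The main rule divides it into *branches*. A step is *$\zeta$-large* if it finds a vertex of degree at least $\zeta\ell$, or leaves two holes of length at least $\zeta\ell$.

A layer is *$x$-ideal* if, up to errors $x$ in arc lengths, it has one of two forms:

* an *insertion*, in which one half-edge is replaced by an arc, possibly trivial, of half-edges of one new vertex;
* a *cut*, in which one matching divides the cycle into two arcs that close up to form two children.

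We also require all other children to have length at most $x$, and all other new vertices to have degree at most $x$.

Rescale a cycle and its main child to length one. The parent map then lifts to a nondecreasing function $\phi$ with $\phi(x+1)=\phi(x)+1$. The *distortion* of the layer is the oscillation of $\phi(x)-x$.

**Lemma 4.2.** *Fix $\varepsilon>0$ and let $\ell\to\infty$.*

(a) *For each $x>0$, with probability tending to one, all layers started from length at least $\varepsilon\ell$ are $x\ell$-ideal.*

(b) *With levels divided by $\ell^\beta$ and lengths by $\ell$, the $\varepsilon$-skeleton converges in law, as a finite tree of branches carrying càdlàg length processes. The limit has no jump at a fixed level or of a fixed size.*

(c) *The sum of the squared distortions of the skeleton layers without a $\zeta$-large step tends to zero in probability as $\ell\to\infty$ and then $\zeta\to0$.*

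*Proof.* Follow one branch, with convergent rescaled initial length, until the length falls below $\varepsilon\ell/4$. Under the free law, the centred walk $(F,B)$, concatenated over the layers, converges to an $\alpha$-stable process. The time scale is $\ell^\alpha$ and the space scale is $\ell$. The density of the main rule is bounded, and it converges to an almost surely continuous functional of the stopped limit. So the stopped walk converges under the main rule too. In probability, it takes $O(\ell^\alpha)$ steps and its lengths are $O(\ell)$.

A layer takes $O(\ell)=o(\ell^\alpha)$ steps. By tightness in the Skorokhod topology, its oscillation with its largest step removed is $o(\ell)$, uniformly over the layers. For any $x'>0$, the number of discarded holes longer than $x'\ell$ is tight. In each of them, the remaining $O(\ell)$ steps of the layer have oscillation $o(\ell)$. By (4), the shorter holes stay below $x\ell$ w.h.p. as $x'\to0$. Now (F) shows that the layers of the branch are ideal.

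By (F) again, the level after $n$ steps is $\sum_{i<n}m/L_{(i)}+o(\ell^\beta)$. So the length process indexed by levels converges, together with the initial lengths of the new branches. Jump sizes have no atoms, by absolute continuity. There is no jump at a fixed level, because each layer has a large step with probability $O(\ell^{-\beta})$.

With probability tending to one, a branch leaves the skeleton through a cycle longer than $\varepsilon\ell/3$. These cycles have disjoint fillings. The supermartingale $\sum v$ therefore bounds the limiting probability of having more than $n$ branches by $C\varepsilon^{-\theta}/n$. This proves (b). It also proves (a), by (4) applied with a smaller skeleton.

Finally, while lengths are $O(\ell)$, each layer satisfies $P(\Theta>x)\le C\ell x^{-\alpha}$. Hence $E\min(\Theta/\ell,\zeta)^2\le C\ell^{-\beta}\zeta^{1-\beta}$. There are $O(\ell^\beta)$ layers, so (F) gives (c). ∎

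**Lemma 4.3.** *Put $\Delta=\eta^7\ell^\beta$. Divide every cycle $C$ of length at least $\eta\ell$ and level $t\in\Delta\mathbb N$ into blocks with lengths in $[\eta\ell,2\eta\ell]$. W.h.p. as $\eta\to0$, every such $C$ has the following properties.*

(a) *There are one or two cycles of level $t+5\Delta$ such that each block has a descendant in one of them. If there are two, they were separated by an $\eta/10$-large step.*

(b) *Suppose $C'$ has level $t+5\Delta$, descends from $C$, and all cycles from $C$ to $C'$ have length at least $\sqrt\eta\,\ell$. Then at least $\eta^{-1/2}/10$ blocks have descendants in $C'$.*

*Proof.* By (3) and (7), we may assume that all lengths are below $\ell/\eta$ and all heights are below $\ell^\beta/\eta$. By the supermartingale $\sum v$, the expected total number of blocks is then $O(\eta^{-8-\theta})$.

Follow the main rule from $C$. Say that a *failure* occurs when the number of descendants of some block has changed by more than half. By Lemma 3.1, a given block fails within $5\Delta$ levels with probability $O(\eta^{7-\beta})$.

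The layer of the first failure is ideal, so it cuts the descendants of each block into at most three pieces. One of these pieces is longer than $\eta\ell/7$. Divide the one or two children longer than $\eta\ell/7$ into new blocks with lengths in $[\eta\ell/50,\eta\ell/25]$, and follow the main rule from each. A second failure has conditional probability $O(\eta^{5-\beta})$. So the expected number of cycles $C$ with two failures is $O(\eta^{4-\theta-2\beta})=O(\eta)$. This proves (a).

In a layer without failure, the side children are shorter than $7\eta\ell$. So the chain in (b) can leave the main rule only at the first failure. If that layer is an insertion, or if there is no failure, all blocks have descendants in $C'$. If it is a cut, the relevant child has length at least $\sqrt\eta\,\ell$ and is made of pieces of length at most $3\eta\ell+o(\ell)$. All but two of these pieces come from whole blocks. This gives (b). ∎

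## 5. Short paths have few ancestors

To *grow* an arc of a hole, call it active and call the rest of the hole frozen. In each *round*, peel all half-edges that were active at the start of the round. New half-edges are active for the next round. Each hole has at most one active arc and one frozen arc. Within a hole, always peel the median of the half-edges still to be peeled in the current round.

After $R$ rounds, every inner path of length at most $R$ from the initial arc has been revealed. When we follow the main rule, a frozen half-edge is *lost* if it is matched or discarded. Losses occur at the two ends of the frozen arc.

**Lemma 5.1.** *The following bounds hold whatever the length of the hole.*

(a) *For any initial arc, the probability of losing at least $S$ frozen half-edges in $R$ rounds is at most $CRS^{-\beta}$.*

(b) *Suppose the initial arc has length at most $S$. Except with probability $2(CRS^{-\beta})^M$, the boundary half-edges at inner distance at most $R$ from it are covered by $C(M+1)$ arcs of length $S$.*

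*Proof.* Let $Z$ be the loss at a step with $n$ half-edges still to be peeled. If $Z\ge z\ge1$, the shorter hole has length at least $n/2+z-2$. By (1), this has probability at most $C(n+z)^{-\alpha}$. The number $n$ strictly decreases within a round. So, summing over all steps of $R$ rounds,
$$\sum E\big[\min(Z/S,1)\mid\text{past}\big]\le CRS^{-\beta}.\tag{8}$$
This proves (a).

For (b), define a cost recursively by $X=\sum\big(\min(Z/S,1)+\mathbf 1_{Z>S}X'\big)$. Here $X'$ is the cost of continuing the growth in the discarded hole. The losses with $Z\le S$ form at most $2+\#\{Z>S\}$ arcs. Hence all matched frozen half-edges are covered by $C(1+X)$ arcs of length $S$.

Take $e^\lambda=cS^\beta/R$. We may assume $\lambda>0$, as otherwise there is nothing to prove. If $Ee^{\lambda X'}\le2$ for every initial state, then (8) gives
$$Ee^{\lambda X}\le\exp(Ce^\lambda RS^{-\beta})\le2 .$$
Induction on the depth of the recursion and Markov's inequality finish the proof. ∎

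For the rest of this section, fix $\kappa\in(0,1)$ and put
$$R=r\ell^\beta,\qquad S=r^{(1-\kappa)/\beta}\ell,\qquad s=r^{(1+\kappa)/\beta}\ell .$$
Then $RS^{-\beta}=r^\kappa$. By Lemma 4.1, w.h.p. any $R$ consecutive levels of a line contain an $s$-hub.

**Corollary 5.2.** *There is $M=M(\kappa)$ such that, w.h.p. as $r\to0$, the following holds on every cycle with level in $R\mathbb N$. Any set of half-edges at mutual inner distance at most $7R$ is covered by $M$ arcs of length $S$.*

*Proof.* Only cycles longer than $S$ matter. Divide them into arcs of length at most $S$. Up to level $\ell^\beta/r$, the expected number of arcs is $O(r^{-2}(\ell/S)^\theta)$, a fixed power of $r$. Apply Lemma 5.1(b) to each arc. ∎

**Lemma 5.3.** *Fix $A>0$ and a deterministic grid of levels with mesh at least $r^A\ell^\beta$. W.h.p. as $r\to0$, the following holds for every cycle on the grid that has length at least $r^A\ell$, or has a descendant cycle of such length. Each of its arcs of length at most $S$ has at most $r^{-6\kappa/\beta}$ ancestors $R$ levels below.*

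At levels less than $R$, we regard $o$ as the only ancestor.

*Proof.* We first work on the spine, in a fixed window of $R$ levels.

*Contractions.* Call $[i,j]$ a *contraction* if some half-edge within $S$ of the mark of $C_j$ has its ancestor farther than $4S$ from the mark of $C_i$.

Wait for the first level at which the length exceeds $8S$. Let $J$ consist of the mark and the $2S$ half-edges on each side of it. Stop when the number of descendants of $J$ on one side of the current mark leaves $(S,3S]$. No contraction is completed before this stopping time.

To estimate this time, (S2) lets us condition the initial mark to lie in a fixed arc $I$ of length $S/10$. Apply Lemma 3.1, with $u=r^{\kappa/3}$, to $I$ and to the arcs of lengths $1.8S$ and $2S$ adjacent to $I$ on each side. On the resulting event, the conditional probability that the initial mark lies in $I$ is $k_R/L_R\ge(1-2u)|I|/L$. If it does, we do not stop within $R$ levels. So we stop within $R$ levels with probability at most $Cr^{\kappa/3}$.

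Restart at each stopping time. The probability that the window contains $M$ contractions with disjoint interiors is then at most $(Cr^{\kappa/3})^M$.

*Nearby hubs.* Put $Q=r^{-\kappa}RSs^{-\alpha}$. By Lemma 3.2(b) and a Chernoff bound, at most $Q$ levels of the window have an $s$-hub within $4S$ of the mark. The exceptional probability is smaller than any power of $r$.

*Bundles.* Suppose that in each layer, the parents of any arc of length at most $9S$ are covered by 12 arcs of length $S$. Call this condition $(*)$.

A *bundle* is a set of half-edges within $S$ of one of them, its leader. Start with the bundle of all half-edges within $S$ of the mark at the top of the window. Follow its ancestors until one of them is farther than $4S$ from the ancestor of the leader. By $(*)$, they can then be split into at most 12 bundles. Continue in the same way with each of these.

A word in $\{1,\dots,12\}^M$ selects a succession of bundles. The ancestors of their leaders give one position at each level. Each position is chosen using only the layers above it. So these positions have the same joint law with the shapes as the marks in (S1). Both estimates above therefore apply to each word.

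Each split ends a contraction. Outside an event of probability $O(r^{\kappa M/3})$, there are thus at most $12^M$ bundles. Each of them meets the $s$-hubs of at most $Q(8S/s+3)$ vertices. For small $r$, the total is less than $r^{-6\kappa/\beta}$.

*All arcs and cycles.* If an arc of length at most $S$ violates this bound, then so does the $S$-neighbourhood of each of its half-edges. Passing from the mark to all arcs therefore costs a factor $C(1+|C_j|/S)$. Except with probability $O(r^B)$, the spine has lengths below $r^{-B}\ell$ and fewer than $r^{-B}\ell^\beta$ levels.

Sum over the grid and apply Lemma 3.3, which costs a factor $Cr^{-A\theta}$. Choose $B$ large, and then $M$ large. By (4) and Lemma 4.2(a), condition $(*)$ holds below all the cycles in the statement, with probability tending to one as $\ell\to\infty$.

Finally, every line meets an $s$-hub within $R$ levels, and lines with distinct ancestors $R$ levels below meet distinct hub vertices. ∎

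Consecutive half-edges of a cycle border a common face. So each arc in Lemma 5.3 has $d$-diameter at most
$$3r^{1-6\kappa/\beta}\ell^\beta.\tag{9}$$

**Proposition 5.4.** *Fix $\kappa'>0$. W.h.p. as $r\to0$, any two vertices at distance at most $r\ell^\beta$ are joined by a path of length at most $r^{1-\kappa'}\ell^\beta$ with at most $r^{-\kappa'}$ non-tree edges.*

*Proof.* Let $\pi$ be a geodesic between them. If $\min_\pi h\le3R$, go through $o$. Otherwise choose $t\in R\mathbb N$ with $R<\min_\pi h-t\le2R$.

The ancestors of $\pi$ at level $t$ lie on one cycle, at mutual inner distance at most $7R$. There is an $s$-hub on or above this cycle. By Corollary 5.2 and Lemma 5.3, $\pi$ has at most $Mr^{-6\kappa/\beta}$ ancestors at level $t-R$.

Two vertices of $\pi$ with the same such ancestor are joined in the tree by a path of length at most $8R$. Use these paths to shortcut $\pi$, so that each class of vertices with a common ancestor is visited only once. Then take $\kappa$ small. ∎

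## 6. Geodesics can be approximated in the tree

**Lemma 6.1.** *Grow an arc of large length $k$ in a hole of length at least $100k$, following the main rule. Call the growth quiet as long as the length has changed by at most $k/2$, at most $k$ frozen half-edges have been lost, and at most $k^\beta$ rounds have begun.*

*Suppose that, while the growth is quiet, each step has conditional probability at least $cs^{-\alpha}$ of being of a prescribed type, and that such a step ends quietness. Then quietness is ended by such a step with probability at least $c'(k/s)^\alpha$.*

*Proof.* It suffices to show that the growth stays quiet for $\varepsilon k^\alpha$ steps with probability at least $\frac12$, for a small constant $\varepsilon$.

By (6), the length condition fails with probability $O(\varepsilon)$. While it holds, each round starts with at least $k/2$ active half-edges. By (1), a step removes $O(1)$ half-edges on average. So at most $\sqrt\varepsilon k^\beta$ rounds begin, except with probability $O(\sqrt\varepsilon)$. Lemma 5.1(a) now controls the losses. ∎

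A *shield* in a window $[t,t+R]$ of the spine is an interval $[i,j]$ in the window, together with a set $U$ of vertices, satisfying two conditions.

* The set $U$ lies inside the filling of $C_t$, has no vertex on or inside $C_{t+R}$, and contains $\gamma_n$ for $i<n<j$.
* Take any path from such a $\gamma_n$ that avoids $\gamma_i,\gamma_j$ and is stopped on leaving $U$. There is a strictly shorter path with the same ends outside the filling of $C_{t+R}$.

The existence of a shield is $\mathcal F_{t+R}$-measurable. If $\rho\notin U$, then every geodesic from $\gamma_n$ to $\rho$, for $i<n<j$, passes through $\gamma_i$ or $\gamma_j$. Any interval of a path with this last property is called *$\rho$-shielded*.

**Lemma 6.2.** *If $R$ is large and $|C_t|\ge CR^{1/\beta}$, then given $\mathcal F_t$, the window $[t,t+R]$ contains a shield of length at least $cR$ with probability at least $c$.*

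*Proof.* Put $s=R^{1/\beta}$. By Lemmas 3.1 and 3.2(a), with probability at least $c$, the first half of the window has an $s$-deep mark on a cycle of length $L\ge100s$. Stop at the first one.

By (S2), it suffices to prove the following under $\mathbb P_L^\bullet$. Fix a boundary arc $I$ of length $s$, regarded as half-edges of one vertex $f$. Then, with probability at least $cs/L$, the path $\gamma$ starts in $I$ and has a shield $[0,j]$ in the window $[0,R/2]$, with $j\ge cR$.

We construct a second large vertex $g$ and three short connections from $f$ to $g$, of which the middle one is the shortest. Put $D=\varepsilon R$ and $k=(D/10)^{1/\beta}$, for a small constant $\varepsilon$. Explore as follows under $\mathbb P_L$.

1. Grow the complement of $I$ for $D$ rounds.
2. Apply Lemma 6.1 to $k$ half-edges in the middle of $I$, prescribing a new vertex $g$ of degree in $[4s,8s]$. On one side, an arc $A_1$ of length at most $3k$ now separates the remaining half-edges of $f$ from those of $g$.
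3. Apply Lemma 6.1 to $k$ half-edges in the middle of the arc of $f$ on that side. Prescribe a matching with a half-edge of $g$ at distance between $s$ and $2s$ from $A_1$. This cuts off a hole $Q$ of length at most $4s$. In cyclic order, $Q$ consists of an arc of $f$, then $A_1$, then an arc of $g$, then an arc $A_2$ of length at most $3k$. The arcs of $f$ and $g$ are longer than $s/10$. Call the other hole $K$.
4. In $K$, grow the complement of the arc of $g$ for $D$ rounds, obtaining $K'$.
5. In $Q$, grow $A_1$ for $D$ rounds and then $A_2$ for $D$ rounds, obtaining $Q'$.

In steps 1, 4 and 5, require each growth to lose fewer than $s/100$ frozen half-edges and to change the length by less than one percent. By Lemma 5.1(a), (6) and Lemma 6.1, all five steps succeed with probability at least $c$. The vertex $g$, and the vertices carrying $A_1\cup A_2$, are then within distance $D/10$ of $f$.

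Now require the target to lie in $K'$, and a half-edge of $K'$ nearest to it to belong to $g$. We have $v(|K'|)\asymp v(L)$, and $g$ has at least $s$ half-edges in $K'$. By rotation invariance, the resulting event $\mathcal E$ satisfies $\mathbb P_L^\bullet(\mathcal E)\ge c_1s/L$.

On $\mathcal E$, a path entering $K$ other than from $g$ needs at least $D$ steps before it uses an edge of $K'$. Since $g$ is within $D/10$ of $f$, the path $\gamma$ passes through $g$. By step 1, it starts in $I$.

Let $\mathcal N(x)$ be the event that $\gamma$ starts in $I$ and meets a new vertex of degree at least $s$ within $x$ levels. By (S2) and Lemma 3.2(b),
$$\mathbb P_L^\bullet(\mathcal N(x))\le C(s/L)(x/R).$$
Choose $D_0=\varepsilon_0R<D/10$ so that this bound at $x=D_0$ is less than $c_1s/(2L)$. Remove from $\mathcal E$ the event that some path of length at most $D_0$ joins the boundary to $g$ without using an edge of $Q'$. The removed part lies in $\mathcal N(D_0)$.

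What remains has probability at least $c_1s/(2L)$ and imposes no condition on the filling of $Q'$. Apply Lemma 6.1 in $Q'$ to $D_0^{1/\beta}$ half-edges in the middle of the arc of $f$, prescribing a matching with $g$. With probability at least $c$, this joins $f$ to $g$ in at most $D_0$ steps. The part of $\gamma$ from $f$ to $g$ then has length at most $D_0$ and uses an edge of $Q'$.

Let $U$ be the set of inner vertices of the filling of $Q$. By step 5, any inner path of $Q$ from $A_1\cup A_2$ that uses an edge of $Q'$ is longer than $D$. So every vertex of $\gamma$ strictly between $f$ and $g$ lies in $U$.

A path from such a vertex that avoids $f$ and $g$ can leave $U$ only through $A_1\cup A_2$. This takes more than $D-D_0$ steps. But its ends are joined through $f$ in at most $D_0+D/10$ steps. All edges revealed in steps 1–3 are revealed by the first $D$ layers, so later spine cycles lie in $K$. We therefore have a shield.

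Finally, discard $\mathcal N(cR)$ for a sufficiently small $c$. This ensures that the shield has length at least $cR$. ∎

Call a path *$r$-nice at scale $\ell$* if, for every vertex $\rho$, its times that are not interior to a $\rho$-shielded interval are covered by $r^{c_0-1}$ intervals of length $r\ell^\beta$. The next lemma is a mean porosity argument in the sense of [KR].

**Lemma 6.3.** *There are $c_0>0$ and a sequence of values $r\to0$ with the following property. For fixed $\zeta,A>0$, w.h.p. under $\mathbb P_L$, uniformly in $L\le A\ell$, the lines of all $\zeta\ell$-hubs are $r$-nice at scale $\ell$.*

*Proof.* Fix a large integer $N$ and put $r=N^{-2n}$. For $0\le q\le n$, divide the levels into nested intervals of *rank* $q$ and length $N^qr\ell^\beta$. Intervals of rank 0 are *leaves*.

Call an interval *successful* if it contains a shield as in Lemma 6.2, or if the length hypothesis of that lemma fails at its start. Choose $N$ so that such a shield in rank $q\ge1$ contains an interval of rank $q-1$ in its interior.

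Given a leaf and $1\le q<n$, test the interval of rank $q$ immediately before the one containing the leaf, provided the two have the same parent. The tested intervals have disjoint interiors. For a uniform leaf in an interval of rank $n$, Lemma 6.2 shows that the number of successes dominates a binomial variable with parameters $n-1$ and $c/2$. So w.h.p., below any fixed multiple of $\ell^\beta$, all but a fraction $e^{-c'n}$ of the leaves have at least $c'n$ successes.

Now consider the part of the spine below some level, and assume that all its lengths exceed $\varepsilon\ell$. For small $r$, all its successes come from shields. Fix $\rho$. Among the windows tested by one leaf, at most one can have $\rho$ in its set $U$.

Call an interval *covered* if it is interior to a shield, in a window of this part, with $\rho\notin U$. A leaf with $c'n$ successes has at least $c'n-1$ ancestors that have a covered grandchild.

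Choose a leaf by uniform descent through the ranks. At each ancestor with a covered grandchild, we enter a covered interval with probability at least $N^{-2}$. So the fraction of leaves that are uncovered and have $c'n-1$ such ancestors is at most $(1-N^{-2})^{(c'n-1)/2}$. This bound is deterministic and holds for all $\rho$.

We have thus bounded the number of uncovered leaves by $r^{c_0-1}$, with $c_0$ independent of $\varepsilon$. This property is determined outside the filling of the top cycle. Lemma 3.3 transfers it to all $\zeta\ell$-hubs. The restrictions on lengths and levels are removed by (4) and (7). ∎

**Proposition 6.4.** *For each $\varepsilon>0$ there is $N$ such that, for large $n$, the following event has $\mathbb P_\ell$-probability at least $1-\varepsilon$ on average over even $\ell\in[n,2n]$. Any two vertices $u,u'$ are joined by a path of length at most $d(u,u')+\varepsilon\ell^\beta$ with at most $N$ non-tree edges.*

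*Proof.* Fix a small $\omega>0$. Call a vertex $x$ *good* if every vertex is within $\omega n^\beta$ of the end of a geodesic from $x$ that is $r$-nice at scale $n$. This property does not depend on the root. By Lemmas 4.1 and 6.3, the root is good w.h.p. as $r\to0$, uniformly over root degrees at most $An$.

Choose $\zeta$ and $A$ so that, with probability close to one, the following hold:

* the vertices of degree in $[\zeta n,An]$ are $\omega n^\beta$-dense;
* at most $A$ vertices have degree at least $n$.

Call the second event $E$. The measure $\mu$ is invariant under re-rooting, and $\mu(\deg o=\ell)\asymp\ell^{-2a}$ [BC, Section 2.1]. Counting maps with two roots gives
$$\sum_{\ell\in[n,2n]}\mathbb P_\ell\big(E,\ \text{some vertex of degree in }[\zeta n,An]\text{ is not good}\big)\le C_{\zeta,A}\sum_{L\in[\zeta n,An]}\mathbb P_L(o\text{ is not good}).$$
So for small $r$ we may assume that all these vertices are good.

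Take an $r$-nice geodesic $\gamma$ whose ends are within $\omega n^\beta$ of $u$ and $u'$. Let $Z$ be the set of its times that are not interior to an $o$-shielded interval. Consider consecutive times $p<q$ of $Z$.

If $p<t<q$, the line of $\gamma_t$ passes through an endpoint of a shielded interval contained in $[p,q]$. That endpoint has smaller height. Iterating, $\gamma_t$ descends from $\gamma_p$ or from $\gamma_q$. Hence for some $t\in[p,q)$, the vertex $\gamma_t$ descends from $\gamma_p$ and $\gamma_{t+1}$ descends from $\gamma_q$, where a vertex counts as its own descendant. So $\gamma_p$ and $\gamma_q$ are joined by a path of length $q-p$ with at most one non-tree edge.

The set $Z$ is covered by $r^{c_0-1}$ disjoint intervals of length at most $r\ell^\beta$. In each of them, join the first and last points of $Z$ using Proposition 5.4 with $\kappa'=c_0/2$. Join the ends of $\gamma$ to $u$ and $u'$ using the same proposition at scale $\omega$, with $\kappa'=\frac12$.

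The excess length is at most $(r^{c_0/2}+4\sqrt\omega)\ell^\beta$. The number of non-tree edges is bounded in terms of $r$ and $\omega$. ∎

## 7. Convergence under $\mathbb P_\ell$

Fix $\zeta,\delta>0$. A half-edge peeled in a $\zeta$-large step is *special*. If that step is a matching, the other half-edge is also special, and the two are *paired*. When the other half-edge is new in its layer, we use its parent instead.

For special $e,e'$ and $t\in\delta\ell^\beta\mathbb N$, let $\lambda_t(e,e')$ be the distance between their ancestors at level $t$, divided by $\ell$. It is $\infty$ if they have no ancestors on a common cycle of that level.

**Lemma 7.1.** *The finite array formed by the rescaled levels of the special half-edges, their pairing, and the numbers $\lambda_t(e,e')$ converges in law, jointly with $\ell^{-\theta}|G|$.*

*Proof.* By (4), it suffices to treat an $\varepsilon$-skeleton. Use Lemma 4.2 and Skorokhod's representation, and condition on the shapes. Only the rotations remain random.

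Cut the skeleton at the grid levels, the branch points and the $\zeta$-large layers. At the cutting layers, the limiting ideal maps act with independent uniform rotations, so their discontinuities are almost surely avoided. It remains to carry finitely many lines down each of the finitely many stretches in between.

Measure positions from one reference line, with cycles rescaled to length one. A layer transforms a position $g$ into $\phi(V+g)-\phi(V)$, where $V$ is a fresh uniform variable. This has mean $g$.

Let $\tilde g$ be computed with the same variables $V$ but with modified maps. Use the limiting ideal map in each layer that has a $\zeta'$-large step, and the identity in the other layers. For fixed $\zeta'$, the joint law of the positions $\tilde g$ converges. So it suffices to show that $E|g-\tilde g|\to0$ as $\ell\to\infty$ and then $\zeta'\to0$.

We use a Yamada–Watanabe estimate with $\psi(x)=\sqrt{x^2+u^2}$. In an omitted layer, $E\psi(g-\tilde g)$ increases by at most the squared distortion divided by $u$.

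In a retained layer, up to an error $o(1)$, the quantity $x=|g-\tilde g|$ becomes $x'=\phi(V+x)-\phi(V)$, with $\phi$ ideal and $V$ uniform. Since $Ex'=x$ and $|x|\le\psi(x)\le|x|+u$, we have $E\psi(x')-\psi(x)\le u$.

The ideal map is linear apart from one jump, or one flat piece, of some size $y$. For $y\le\frac12$ we have $\operatorname{Var}x'\le4xy^2$. Indeed, a jump falls in the interval with probability $x$. The overlap of the interval with a flat piece is at most $y$ and has mean $xy$. Since $\psi''(z)\le1/z$,
$$\psi(x')-\psi(x)-\psi'(x)(x'-x)\le (x'-x)^2/x .$$
So the increase in this layer is at most $C\min(u,y^2)$. Altogether,
$$E|g-\tilde g|\le u+C\sum_y\min(u,y^2)+u^{-1}\sum_{\rm omitted}(\text{distortion})^2+o(1).$$
By Lemma 4.2(c), $\sum y^2<\infty$, and the last sum vanishes as $\zeta'\to0$. Letting $u\to0$ proves the convergence of the array.

Finally, $|G|$ is the sum of the numbers of faces in the holes hanging off the skeleton. By [BC, Proposition 3.4], $L^{-\theta}|G|$ converges in law under $\mathbb P_L$ and has bounded mean. The macroscopic fillings are independent of the rotations, so their contributions converge jointly with the array. The holes shorter than $x\ell$, cut off in $O(\ell^\alpha)$ steps, contribute in mean at most $C\ell^\alpha\sum_{y\le x\ell}y^{\theta-a}=O(\sqrt x\,\ell^\theta)$. ∎

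**Proof of the convergence in Theorem 2.** Given $\varepsilon$, take $N$ from Proposition 6.4 and put $\omega=\varepsilon/(N+1)$. For small $\eta$, put $\delta=\eta^7$, $\Delta=\delta\ell^\beta$ and $\zeta=\delta^{2/\beta}$. Let $\chi\ge0$ be continuous, equal to $0$ on $[0,10\eta]$ and to $1/\eta$ on $[20\eta,\infty)$.

Define a weighted graph $H$ whose vertices are $o$ and the special half-edges. Its edges are:

* an edge from each $e$ to $o$, of weight $\ell^{-\beta}h(e)$;
* an edge of weight $\omega$ between paired half-edges;
* for each grid level $t$ with $\lambda_t(e,e')<\infty$, an edge from $e$ to $e'$ of weight
$$\ell^{-\beta}\big(h(e)+h(e')-2t\big)+\omega+\chi(\lambda_t(e,e')).$$

By Lemma 7.1, $(H,\ell^{-\theta}|G|)$ converges in law. We show that, on the event of Proposition 6.4 and w.h.p. as $\eta\to0$, the space $H$ is within $C\varepsilon$ of $\ell^{-\beta}G$.

*Lower bound on $d_H$.* Apply (9) with $r=\eta^\beta$ and $\kappa$ small. Arcs of length $20\eta\ell$ on the relevant grid cycles have diameter at most $\omega\ell^\beta$. Also $\operatorname{diam}G\le\ell^\beta/\eta$. Hence $\ell^{-\beta}d\le d_H$.

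*Upper bound on $d_H$.* Let $\pi(u)$ be the highest special half-edge on the line of $u$, or $o$ if there is none. By Lemma 4.1, it is within $\Delta$ levels of $u$. If $u'$ is an ancestor of $u$, then
$$d_H(\pi u,\pi u')\le\ell^{-\beta}d(u,u')+\omega+3\delta .$$

We claim that $d_H(\pi u,\pi u')\le C(\omega+\delta)$ for every edge $uu'$. At heights below $3\Delta$, go through $o$. Otherwise take the grid level $t$ with $\Delta<\min(h(u),h(u'))-t\le2\Delta$. The ancestors $e,e'$ of $u,u'$ at level $t$ lie on one cycle $C$. They are also the ancestors of $\pi u,\pi u'$. If they are within $10\eta\ell$ of each other, the claim follows.

Otherwise, consider the inner path that goes up the tree from $e$ to $u$, crosses to $u'$, and goes down to $e'$. Each cycle of level $t+5\Delta$ above $C$ lies on one side of this path. Its ancestors therefore lie in one of the two closed arcs between $e$ and $e'$.

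Both arcs contain whole blocks. So Lemma 4.3(a) gives two cycles, one on each side, separated by a large matching. The ancestors on $C$ of the corresponding pair also separate the ancestors of these two cycles. Since every block contains an ancestor of one of the two cycles, the ancestors of the pair lie within $10\eta\ell$ of $e$ and $e'$ respectively. Three edges of $H$ now prove the claim.

A path with $N$ non-tree edges may be taken to have at most $2N+2$ ancestral segments. Hence $d_H(\pi u,\pi u')\le\ell^{-\beta}d(u,u')+C\varepsilon$.

*Averaged convergence.* Let $\mathcal L_\ell$ be the law of the pair in Theorem 2. For each $\varepsilon$, we have found one law whose Prokhorov distance to $\mathcal L_\ell$, averaged over $[n,2n]$, is at most $C\varepsilon$ for all large $n$. These laws form a Cauchy family as $\varepsilon\to0$. By completeness, $\mathcal L_\ell$ converges to some law $\mathcal L$ outside a set of integers of density zero.

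*Removing the exceptional set.* Follow the main branch until the first step that finds a vertex of degree at least $\zeta\ell$. Let $L^*$ be the length of the hole after that step. The stable process in Lemma 4.2 has positive jumps immediately. So as $\ell\to\infty$ and then $\zeta\to0$, the following hold in probability:

* the number of steps is $o(\ell^\alpha)$ and the level is $o(\ell^\beta)$;
* $L^*/\ell\to1$;
* the discarded lengths $y_i$ satisfy $\sum y_i^\theta=o(\ell^\theta)$.

By (7), replacing $G$ by the filling of this hole changes the rescaled pair by $o(1)$. The filling has law $\mathbb P_{L^*}$.

For any $p$, the probability that we stop within $\ell^\alpha$ steps with $L^*=p$ is at most $C\ell^\alpha(\zeta\ell)^{-a}=C_\zeta/\ell$. So $L^*$ avoids the exceptional set w.h.p. It follows that $\mathcal L_\ell\to\mathcal L$ along all even $\ell$. ∎

## 8. Topology and dimension

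We use Whyburn's theorem in the form given in [M1, Theorem 2]. Let compact geodesic spaces homeomorphic to $\mathbb S^2$ converge to a space that is not a point. Suppose that for each $\omega>0$ there is $\delta>0$ such that, eventually, every loop of diameter at most $\delta$ is contractible in its $\omega$-neighbourhood. Then the limit is homeomorphic to $\mathbb S^2$.

Fix $\omega>0$ and put $\Delta=\eta^7\ell^\beta$. We show that the following hold w.h.p. as $\eta\to0$.

**(T1)** At most one cycle of level $3\Delta$ has a vertex of height at least $\omega\ell^\beta$ in its filling.

**(T2)** No simple closed path $\Gamma$ with diameter at most $\Delta$ and $\min_\Gamma h>\Delta$ separates $o$ from a vertex $y$ with $d(y,\Gamma)\ge\omega\ell^\beta$.

By Lemma 4.1 and (4), every cycle with descendants $\omega\ell^\beta/2$ levels higher belongs to the $\varepsilon$-skeleton, w.h.p. as $\varepsilon\to0$. The limiting skeleton does not branch at level zero. This proves (T1).

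For (T2), suppose that $\Gamma$ and $y$ exist. Take $t\in\Delta\mathbb N$ with $\Delta<\min_\Gamma h-t\le2\Delta$. Let $C,C'$ be the cycles of levels $t,t+5\Delta$ on the line of $y$. By the preceding paragraph, Lemma 4.3(b) applies to them.

Every line from $C'$ meets $\Gamma$. So the ancestors of $C'$ on $C$ are at mutual inner distance at most $7\Delta$. By Corollary 5.2 with $r=\eta^7$ and $\kappa=\frac12$, they meet a bounded number of blocks. This contradicts Lemma 4.3(b).

By (T1) and (T2), every simple closed path of diameter at most $\Delta$ has a side of diameter at most $3\omega\ell^\beta$.

Glue into each face a hemisphere whose equator has length equal to the degree of the face. This gives a geodesic sphere that contains $G$ isometrically, within Hausdorff distance $\log^2\ell$. Any loop can be pushed onto the graph, and then decomposed into simple closed paths and backtracks. So small loops are contractible in small neighbourhoods.

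The limit is not a point, by Lemma 3.1. Apply Skorokhod's representation jointly to the spaces and to the admissible values of $\delta$ for rational $\omega$, which are tight away from zero. Whyburn's theorem shows that the limit is a sphere.

**Lower bound on the dimension.** Work under $\mathbb P_\ell^\bullet$. Put $S=\varepsilon\ell$ and $K=\varepsilon^{-\kappa}$, with $\kappa$ small. Stop at the first step at which the length is at most $S$ or the exploration dies.

By (5), from any length above $S$, the probability of dying or jumping below $S/K$ is at most $CK^{-1/2}$ times that of jumping below $S/2$. So the stopped hole has length in $[S/K,S]$ with probability $1-O(K^{-1/2})$. By Lemma 3.1, the target is then at distance at least $(S/K^2)^\beta$ from its boundary, except with probability $O(K^{-\beta})$.

We next bound the number of edges in its filling. The followed length stays below $KS$ except with probability $O(1/K)$. A step from length $L$ reveals or discards on average at most $C\sqrt L$ edges. By Lemma 3.2(c), the expected number of edges accumulated before the length exceeds $KS$ is at most $C(KS)^{3/2}S^\beta=CK^{3/2}S^\theta$.

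Thus, except with probability $O(K^{-\beta})$, the ball of radius $\frac12(S/K^2)^\beta$ about the target contains at most $K^2S^\theta$ edges.

Under $\mathbb P_\ell$, the number of edges is at least $|G|-1$, and $\ell^{-\theta}|G|$ has a positive limit. On the event $|G|\ge x\ell^\theta$, the same estimate therefore holds for a uniform edge, with constants depending on $x$.

Let $\mathfrak m$ be a subsequential limit of the uniform measure on edges. Apply Borel–Cantelli over dyadic $\varepsilon$, and let $\kappa\to0$. This gives
$$\liminf_{r\to0}\frac{\log\mathfrak m(B(y,r))}{\log r}\ge\mathsf d\qquad\text{for }\mathfrak m\text{-almost every }y.$$
The mass distribution principle gives dimension at least $\mathsf d$. The upper bound was proved in Section 4. This completes the proof of Theorem 2. ∎

## 9. Fixed size: proof of Theorem 1

Let $Z_p$ be the law of $|G|$ under $\mathbb P_{2p}$ biased by $|G|$. The proof of [BC, Proposition 3.4] shows that its generating function is $g\,y(g)^p$, where $y=g\Phi(y)$ and
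$$\Phi(y)=\frac{4\kappa_{\mathbf q}}{1-\sum_{k\ge1}\binom{2k-1}kq_k\,(y/4\kappa_{\mathbf q})^{k-1}},\qquad \Phi(y)-y\sim c(1-y)^\theta\quad(y\uparrow1).$$
So $\Phi$ generates an aperiodic law of mean one in the domain of attraction of a $\theta$-stable law. Lagrange inversion and Gnedenko's local limit theorem give
$$Z_p(n+1)=p\,n^{-1-1/\theta}\big(\varphi(-pn^{-1/\theta})+o(1)\big),\tag{10}$$
uniformly in $p$. Here $\varphi$ is a continuous, strictly positive stable density.

Subdivide the root edge, so that the root has degree 2. Perform $\varepsilon n^{\alpha/\theta}$ steps of the filled-in peeling by layers of [BC]. In $B_n^\dagger$, fill in at each split the hole with fewer faces. Let $2P$ be the final length and let $V$ be the number of closed faces.

First consider the infinite map $B_\infty^\dagger$. By [BC, Theorem 4.2], $n^{-1/\theta}P$, $n^{-1}V$ and the current level divided by $n^{1/\mathsf d}$ converge jointly. The limits are positive, and they tend to zero with $\varepsilon$. Given the length process, the filled holes are independent Boltzmann maps. By (7), the explored region therefore has diameter $o(n^{1/\mathsf d})$ in probability, as $n\to\infty$ and then $\varepsilon\to0$.

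Consider an explored region with $P=p$ and $V=m<n/2$. The ratio of its probabilities in $B_n^\dagger$ and in $B_\infty^\dagger$ is
$$\frac{n\,Z_p(n-m)}{(n-m)\,p\,Z_1(n)} .$$
By (10), this ratio tends to one in the same limit. Hence, up to errors that vanish with $\varepsilon$, we may replace $B_n^\dagger$ by a map of law
$$\mathbb P_{2P}(\,\cdot\mid |G|=n-V),$$
with $(P,V)$ sampled from the infinite map.

The largest filled hole has length of order $n^{1/\theta}$. By (10), its number of faces satisfies a local limit theorem. So adding to $V$ an independent uniform integer in $[0,\varepsilon'n]$ changes the law of $(P,V)$ by $o(1)$ in total variation, as $n\to\infty$ and then $\varepsilon'\to0$. By (10) again, the resulting mixture is close in total variation to
$$\mathbb P_{2P}\big(\,\cdot\mid n-V-\varepsilon'n\le|G|\le n-V\big).\tag{11}$$

The conditioning in (11) has positive limiting probability, and its boundary has limiting probability zero. By Theorem 2, maps of law (11), rescaled by $n^{-1/\mathsf d}$, converge in distribution. Letting $\varepsilon'\to0$ and then $\varepsilon\to0$ shows that the laws of $n^{-1/\mathsf d}B_n^\dagger$ form a Cauchy sequence. They therefore converge.

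Up to an arbitrarily small error, (11) has bounded density with respect to a mixture of laws $\mathbb P_L$ with $L\asymp n^{1/\theta}$. So the results of Section 8 apply to the filling of the remaining hole of $B_n^\dagger$, outside an event whose probability vanishes with $\varepsilon$.

Collapsing the explored region is 1-Lipschitz, and it is a local isometry outside an arbitrarily small ball about the root. The limit of $n^{-1/\mathsf d}B_n^\dagger$ therefore has dimension $\mathsf d$.

Finally, take a simple closed path of small diameter in $B_n^\dagger$. If it avoids the explored region, (T1) and (T2) for the filling show that it has a small side. If it meets that region, its image in the filling has small height, and (T1) gives the same conclusion. Whyburn's theorem applies as in Section 8, so the limit is homeomorphic to $\mathbb S^2$. ∎
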